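\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\coker}{coker}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\rgamma}{\mathbf{R}\Gamma}
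\numberwithin{equation}{section}

\begin{document}

\title{On anticyclotomic $p$-adic heights and the infinitude of shadow lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\QQ$ be an elliptic curve of rank two, and let $p$ be an odd good ordinary prime for which $\Sha(E/\QQ)[p^\infty]$ is finite. The anticyclotomic universal norms of a suitable imaginary quadratic field span a ``shadow line'' in $E(\QQ)\otimes\QQ_p$. Balakrishnan, \c{C}iperiani, Mazur and Rubin conjectured that infinitely many lines arise in this way. We prove their conjecture, and show that each line comes from at most eight fields. The proof rests on a transcendence theorem for anticyclotomic $p$-adic heights, valid in every rank. We also deduce, for all but a bounded number of these fields, the order of vanishing of the Bertolini--Darmon--Prasanna $p$-adic $L$-function predicted by Agboola and Castella, when $p>3$ and $E[p]$ is irreducible.
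\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $E$ be an elliptic curve over $\QQ$ and $p$ an odd prime of good ordinary reduction. Let $K$ be an imaginary quadratic field in which $p$ splits, and let $K_n$ be the $n$-th layer of its anticyclotomic $\ZZ_p$-extension $K_\infty$. The universal norms of this tower span the subspace
$$L_K:=\QQ_p\otimes_{\ZZ_p}\bigcap_{n\geq0}\Tr_{K_n/K}\bigl(E(K_n)\otimes\ZZ_p\bigr)\subset E(K)\otimes\QQ_p.$$
Under the Heegner hypothesis, and assuming the finiteness of Tate--Shafarevich groups along the tower, Mazur and Rubin showed that $L_K$ is a line \cite[Corollary 4.4]{MR}. It is called the \emph{shadow line} of $K$.

Suppose that $E$ has rank two and that its twist $E^K$ has rank one. The sign conjecture of \cite{MR} then places $L_K$ in the plane $E(\QQ)\otimes\QQ_p$, which does not depend on $K$. Mazur and Rubin asked how the line moves in this plane when $K$ varies. The question was studied numerically by Balakrishnan, \c{C}iperiani, Mazur and Rubin \cite{BCMR}. They conjecture that there are infinitely many shadow lines (see the opening section of loc.\ cit.), and they ask whether $L_K$ even determines $K$. Their computations distinguish many lines for particular pairs $(E,p)$. We know of no pair for which infinitely many had been shown to exist.

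This article treats three topics.
\begin{itemize}
\item[(a)] The vanishing of anticyclotomic heights, for all fields $K$ simultaneously.
\item[(b)] The conjecture that there are infinitely many shadow lines.
\item[(c)] Consequences for anticyclotomic Iwasawa theory in rank two.
\end{itemize}
The results are described in \S\S\ref{i1}, \ref{i2} and \ref{i3}.

\subsection{Anticyclotomic heights}\label{i1}

Let $\langle\cdot,\cdot\rangle_K$ be the Mazur--Tate height pairing on $E(K)$ attached to $K_\infty/K$. Let $E(K)^-$ be the subgroup on which complex conjugation acts by $-1$. For $v\in E(\QQ)\otimes\QQ_p$, we write $r(v)$ for the least number of points of $E(\QQ)$ whose $\QQ_p$-span contains $v$.

\begin{theorem}[See Theorem \ref{main}]\label{thmA}
For every non-zero $v\in E(\QQ)\otimes\QQ_p$ we have
$$\sum_K\rank\{R\in E(K)^-\mid\langle v,R\rangle_K=0\}\leq r(v)(r(v)+2),$$
where $K$ runs over all imaginary quadratic fields in which $p$ splits.
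\end{theorem}

The pairings in this sum belong to unrelated $\ZZ_p$-extensions. However, all of them are computed, up to scalars, by a single linear form on the Lie algebra of a single semi-abelian variety over $\QQ$. Each relation $\langle v,R\rangle_K=0$ thus produces an algebraic point on one fixed analytic subgroup, and a transcendence argument bounds the rank of the group of such points.

\begin{remark}
The study of $p$-adic heights by transcendence methods on extensions of $E$ by $\GG_m$ goes back to Bertrand \cite{Ber}, who treated curves with complex multiplication. Our argument is an instance of Schneider's method in several variables, as developed by Waldschmidt \cite{Wal}, and we present it with Laurent's interpolation determinants \cite{Lau}. We take auxiliary functions of much larger degree along the torus than along $E$. With equal degrees, the same count would give the bound $2r(v)(r(v)+1)$.
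\end{remark}

\subsection{Shadow lines}\label{i2}

Let $\cK$ be the set of imaginary quadratic fields $K$ of discriminant $D_K<-4$ such that $p$ and all bad primes of $E$ split in $K$, and $\ord_{s=1}L(E^K,s)=1$.

\begin{theorem}[See Theorem \ref{shadow}]\label{thmB}
Suppose that $E(\QQ)$ has rank two and that $\Sha(E/\QQ)[p^\infty]$ is finite. Then $L_K$ is a line in $E(\QQ)\otimes\QQ_p$ for all but at most three $K\in\cK$, and each line equals $L_K$ for at most eight $K\in\cK$. In particular, there are infinitely many shadow lines.
\end{theorem}

\begin{remark}
Theorem \ref{shadow} covers every even rank $r\geq2$, with $r(r+2)$ in place of eight. It therefore applies under the standing assumptions of \cite{BCMR}, where only the analytic rank is required to be two. We make no assumption on Tate--Shafarevich groups over the fields $K_n$. The assumption over $\QQ$ has been verified for many pairs $(E,p)$ by Stein and Wuthrich \cite{SW}, for example for the curve 389a1 and $p=5$.
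\end{remark}

\begin{remark}
Theorem \ref{thmB} answers the question whether $L_K$ determines $K$ only up to eight possibilities. We do not prove that $K\mapsto L_K$ is injective, and we do not prove the equidistribution conjectures of \cite{BCMR}.
\end{remark}

\subsection{Anticyclotomic Iwasawa theory}\label{i3}

By Theorem \ref{thmB}, the shadow line almost always avoids any given line. We apply this first to the kernel of the $p$-adic logarithm, and then to the isotropic lines of the cyclotomic height.

Let $\cL_p^{\rm BDP}(E/K)$ be the $p$-adic $L$-function of Bertolini--Darmon--Prasanna, normalized as in \cite{BCS}, so that it interpolates $L$-values rather than their square roots. Agboola and Castella \cite{AC} conjecture that its order of vanishing at the trivial character is $2(\max\{r^+,r^-\}-1)$, where $r^+$ and $r^-$ are the ranks of $E$ and $E^K$. Under mild hypotheses, they prove that this number is a lower bound.

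\begin{theorem}[See Theorems \ref{bdp} and \ref{cyc}]\label{thmC}
Keep the assumptions of Theorem \ref{thmB}.
\begin{itemize}
\item[(i)] Suppose that $p>3$ and that $E[p]$ is irreducible. For all but at most eight $K\in\cK$ of odd discriminant, $\cL_p^{\rm BDP}(E/K)$ vanishes to order exactly two at the trivial character.
\item[(ii)] Suppose that the cyclotomic $p$-adic height on $E(\QQ)$ is not identically zero. For all but at most sixteen $K\in\cK$, the cyclotomic height is non-degenerate on all but finitely many character components of $E(K_\infty)\otimes\overline\QQ_p$.
\end{itemize}
\end{theorem}

\subsection{Organization}

In \S\ref{sec MT} we recall the pairings of Mazur and Tate. Theorem \ref{thmA} is restated in \S\ref{sec st} and proved in \S\ref{sec pf}. In \S\ref{sec sh} we construct non-zero universal norms and deduce Theorem \ref{thmB}. In \S\ref{sec app} we compute some Selmer complexes near the trivial character and prove Theorem \ref{thmC}. The appendices contain the zero estimate and the determinant estimate used in \S\ref{sec pf}.

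\subsection{Notation}

The curve $E$ and the prime $p$ are fixed throughout. We fix an embedding $\overline\QQ\subset\overline\QQ_p$, so that every quadratic field in which $p$ splits is a subfield of $\QQ_p$. For such a field $K$, we write $\fp$ for the corresponding prime and $\bar\fp$ for its conjugate. We put $\Gamma:=\Gal(K_\infty/K)$ and $\Lambda:=\ZZ_p[[\Gamma]]$, and fix a topological generator $\gamma\in\Gamma$. We write $T:=T_p(E)$ and $V:=T\otimes\QQ_p$.

Let $\cE$ be the smooth model of $E$ over $\ZZ_{(p)}$. Let $\widehat E$ be its formal group over $\ZZ_p$, with the usual parameter $z=-x/y$. The absolute logarithmic Weil height is denoted by $h$, and the N\'eron--Tate height by $\hat h$.

\section{Anticyclotomic heights}

\subsection{Mazur--Tate pairings}\label{sec MT}

We collect what we need from \cite{MT}.

Identify $E$ with its dual, and let $\cP$ be the Poincar\'e biextension of $\cE\times\cE$ by $\GG_m$. It is a $\GG_m$-torsor with two partial group laws, and we write $\cP_{P,R}$ for its fibre over $(P,R)$. For $P\in E(\QQ)$, one law makes
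$$G_P:=\cP|_{\{P\}\times E}$$
a commutative algebraic group over $\QQ$. It is the extension of $E$ by $\GG_m$ classified by $P$, and we write it additively. Multiplication by $b\geq1$ for the other law is written
$$[b]:\cP_{P,R}\to\cP_{bP,R}.$$
It satisfies $[b](ax)=a^b[b]x$ for $a\in\GG_m$. We call a function on $\cP$ \emph{bi-additive} (or \emph{bi-multiplicative}) if it is a homomorphism for both laws.

The biextension carries two further structures.
\begin{itemize}
\item The \emph{canonical adelic metric} (see \cite[\S9.5]{BG} and \cite[\S\S1--2]{MT}). For each place $w$ of a number field $F$, this is a bi-multiplicative function $\|\cdot\|_w$ on $\cP(F_w)$ with $\|ax\|_w=|a|_w\|x\|_w$. If $w$ is finite with uniformizer $\varpi_w$, then $\|x\|_w=|\varpi_w|_w^{\nu_w(x)}$ with $\nu_w(x)\in\QQ$. For $x\in\cP(F)$, almost all $\nu_w(x)$ are zero. At a place of good reduction, $\nu_w(x)=0$ exactly when $x$ is integral.
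\item The \emph{formal splitting} (see \cite[\S1.9]{MT}). Since the reduction at $p$ is ordinary, the restriction of $\cP$ to $\widehat E\times\widehat E$ has a unique trivialization as a biextension over $\ZZ_p$. We view it as a bi-multiplicative $\GG_m$-valued function $s$ with $s(ax)=as(x)$.
\end{itemize}

Let $\lambda=\sum_w\lambda_w:\mathbb A_F^\times/F^\times\to\ZZ_p$ be a continuous homomorphism. For each finite place $w$ there is a canonical bi-additive function $\psi_w:\cP(F_w)\to\QQ_p$ with $\psi_w(ax)=\lambda_w(a)+\psi_w(x)$. If $w\nmid p$, it is $\lambda_w(\varpi_w)\nu_w$. If $w\mid p$, it agrees with $\lambda_w\circ s$ on the integral points above $\widehat E\times\widehat E$.

\begin{definition}
The \emph{Mazur--Tate pairing} of $P,R\in E(F)$ is
$$\langle P,R\rangle_\lambda:=\sum_{w\nmid\infty}\psi_w(x),$$
where $x$ is any point of $\cP_{P,R}(F)$. We extend it $\QQ_p$-bilinearly. If $F=K$ and $\lambda$ is the reciprocity map onto $\Gamma=\gamma^{\ZZ_p}\simeq\ZZ_p$, we denote it by $\langle\cdot,\cdot\rangle_K$.
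\end{definition}

The pairing is symmetric, linear in $\lambda$, and compatible with automorphisms of $F$. For a finite extension $F'/F$ it satisfies
\begin{equation}\label{proj}
\langle P,R\rangle_{\lambda\circ{\rm N}_{F'/F}}=\langle\Tr_{F'/F}P,R\rangle_\lambda\qquad(P\in E(F'),\ R\in E(F)).
\end{equation}
Its denominators are bounded in terms of the exponents of the component groups of $E/F$ and of the groups of points over the residue fields above $p$. See \cite[\S\S1 and 3]{MT} for these facts.

In the tower $K_\infty/K$ the bad primes are unramified and the residue fields above $p$ are finite. Hence there is an integer $c$ such that
\begin{equation}\label{den}
\langle E(K_n),E(K_n)\rangle_\mu\subset p^{-c}\ZZ_p
\end{equation}
for every $n$ and every continuous $\mu:\mathbb A_{K_n}^\times/K_n^\times\to\ZZ_p$.

\begin{lemma}\label{kernel}
The subgroups $E(\QQ)$ and $E(K)^-$ are isotropic for $\langle\cdot,\cdot\rangle_K$, and $L_K$ lies in the kernel of this pairing.
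\end{lemma}

\begin{proof}
Complex conjugation sends $\lambda$ to $-\lambda$, which gives the first claim. The second is \cite[Proposition 4.5.2]{MT}. It follows from \eqref{proj} and \eqref{den}, because $\lambda\circ{\rm N}_{K_n/K}$ takes values in $p^n\ZZ_p$.
\end{proof}

\subsection{Statement}\label{sec st}

The main result of this section needs no hypothesis on $E$ beyond good ordinary reduction at $p$.

\begin{theorem}\label{main}
Let $P_1,\ldots,P_r\in E(\QQ)$ be linearly independent, and let $v=\sum_jv_jP_j$ be a non-zero vector with $v_j\in\QQ_p$. Then
$$\sum_K\rank\{R\in E(K)^-\mid\langle v,R\rangle_K=0\}\leq r(r+2),$$
the sum being over the imaginary quadratic fields in which $p$ splits.
\end{theorem}

\subsection{Proof of Theorem \ref{main}}\label{sec pf}

The groups $E(K)^-\otimes\QQ$ belong to different characters of $\Gal(\overline\QQ/\QQ)$, so their sum in $E(\overline\QQ)\otimes\QQ$ is direct. It is therefore enough to consider linearly independent points
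$$R_i\in E(K^{(i)})^-\quad\text{with}\quad\langle v,R_i\rangle_{K^{(i)}}=0\qquad(1\leq i\leq m),$$
where the fields $K^{(i)}$ need not be distinct, and to show that $m\leq r(r+2)$. Let $F\subset\QQ_p$ be the compositum of these fields. We are free to replace the $P_j$ and the $R_i$ by non-zero multiples, and we assume that $P_j\in\widehat E(p\ZZ_p)$ for all $j$.

There are four steps. In \S\ref{step1} we lift the $R_i$ to a semi-abelian variety. In \S\ref{step2} we define auxiliary functions on it. In \S\ref{step3} we describe their values, both arithmetically and $p$-adically. In \S\ref{step4} we compare the two descriptions.

\subsubsection{Lifting the points}\label{step1}

Put
$$G:=G_{P_1}\times_E\cdots\times_EG_{P_r}.$$
This is an extension of $E$ by $\GG_m^r$ over $\QQ$. We write its points as $g=(g_1,\ldots,g_r)$, and denote the projection by $\pi:G\to E$. Let $G^\circ\subset G(\QQ_p)$ be the subgroup of integral points above $\widehat E(p\ZZ_p)$ such that $s(g_j)\in1+p^2\ZZ_p$ for all $j$.

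\begin{lemma}\label{lift}
Let $R\in E(K)^-$ satisfy $\langle v,R\rangle_K=0$. Then a non-zero multiple of $R$ has a lift $y\in G(K)\cap G^\circ$ such that
\begin{equation}\label{hyper}
\sum_{j=1}^rv_j\log_ps(y_j)=0.
\end{equation}
\end{lemma}

\begin{proof}
Choose $x\in G(K)$ above $R$. For each $j$, the family $(\nu_w(x_j))_w$ is a divisor of $K$ with rational coefficients. The class group is finite, so a positive multiple of this divisor is principal. After replacing $x$ by a multiple and translating it by a point of $\GG_m^r(K)$, we may thus assume that $\nu_w(x_j)=0$ for all $j$ and all finite $w$. Passing to a further multiple, we may assume that $x$ and its conjugate $\bar x$ both lie in $G^\circ$.

Put $y:=x-\bar x$. Then $\bar y=-y$, we have $\nu_w(y_j)=0$ for all finite $w$, and $\pi(y)=nR$ for some $n>0$.

Identify $K_\fp$ and $K_{\bar\fp}$ with $\QQ_p$. The anticyclotomic character satisfies $\lambda_{\bar\fp}=-\lambda_\fp$. On $\ZZ_p^\times$ we have $\lambda_\fp=c_K\log_p$, where $c_K\neq0$ because $K_\infty/K$ is ramified. The places prime to $p$ do not contribute to the pairing, and so
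$$n\langle P_j,R\rangle_K=c_K\log_ps(y_j)-c_K\log_ps(\bar y_j)=2c_K\log_ps(y_j).$$
Multiplying by $v_j$ and summing over $j$ gives \eqref{hyper}.
\end{proof}

The condition \eqref{hyper} does not involve $K$. We apply the lemma to each $R_i$ and obtain a homomorphism
$$\eta:\ZZ^m\to G(F)\cap G^\circ$$
such that $\pi\circ\eta$ is injective and every $\eta(n)$ satisfies \eqref{hyper}.

\subsubsection{Auxiliary functions}\label{step2}

Choose a section $e$ of the torsor $\cP$ over a Zariski neighbourhood $\Omega\subset\cE\times\cE$ of the origin of the special fibre. Define a function $\vartheta$ on $\cP|_\Omega$ by
$$x=\vartheta(x)\,e(P,R)\qquad(x\in\cP_{P,R}).$$
It is a rational function on $\cP$, defined over $\QQ$. Both $\vartheta$ and $s$ trivialize the torsor over $\widehat E\times\widehat E$. Hence there is a series $u\in\ZZ_p[[z_1,z_2]]^\times$ such that
\begin{equation}\label{theta}
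\vartheta(x)=s(x)\,u(z(P),z(R))
\end{equation}
for all integral $x\in\cP_{P,R}$ with $P,R\in\widehat E(p\ZZ_p)$.

Let $\Theta=\Theta^+-\Theta^-$ be the divisor of $e$ on $E\times E$, written with $\Theta^\pm$ effective and supported outside $\Omega$. Let $c_0$ be the degree of $\Theta^++\Theta^-$ on a fibre $\{P\}\times E$.

For $1\leq j\leq r$ and $b\geq1$, define a rational function on $G$ by
$$\vartheta_{j,b}(g):=\vartheta([b]g_j),$$
and put $\vartheta_{j,0}:=1$. This function is regular and non-zero at every point of $G^\circ$. It is homogeneous of degree $b$ for the $j$-th factor of $\GG_m^r$, and invariant under the other factors. The curve $\{bP_j\}\times E$ meets $\Omega$, so the polar divisor of $\vartheta_{j,b}$ on $G$ is the pull-back of a divisor on $E$ of degree at most $c_0$.

Let $L\geq N\geq2$ be integers. \emph{From now on, implied constants are independent of $L$ and $N$.} We consider the
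$$\Delta:=N^rL^{r+1}$$
functions
\begin{equation}\label{mon}
(z\circ\pi)^a\prod_{j=1}^r\vartheta_{j,N}^{\,q_j}\,\vartheta_{j,b_j}\qquad(0\leq a,q_j<L,\quad0\leq b_j<N),
\end{equation}
and number them $f_1,\ldots,f_\Delta$.

The function \eqref{mon} has weight $(q_jN+b_j)_j$ under $\GG_m^r$. This weight determines all the $q_j$ and $b_j$, and the powers of $z$ are linearly independent. So the $f_k$ are linearly independent over $\overline\QQ$. Their poles on $G$ are bounded by the pull-back of one effective divisor on $E$, of degree at most $3L+rc_0(L+N)$. Thus any linear combination of them has type $(NL,c_1L)$ in the sense of Appendix \ref{app zero}, where $c_1:=3+2rc_0$.

\subsubsection{Values of the auxiliary functions}\label{step3}

Put $\Sigma:=\{0,1,\ldots,(r+1)N\}^m$.

\begin{lemma}\label{arith}
For $n\in\Sigma$, the point $(1:f_1(\eta(n)):\cdots:f_\Delta(\eta(n)))\in\mathbb P^\Delta(F)$ has height $\ll LN^2$.
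\end{lemma}

\begin{proof}
Let $1\leq b\leq N$, and put $R:=\pi(\eta(n))$ and $x:=[b]\eta(n)_j$. At every place $w$ of $F$ we have
$$\log|\vartheta(x)|_w=\log\|x\|_w-\log\|e(bP_j,R)\|_w.$$

If $\epsilon_1,\ldots,\epsilon_m$ is the standard basis of $\ZZ^m$, bi-multiplicativity gives
$$\log\|x\|_w=b\sum_in_i\log\|\eta(\epsilon_i)_j\|_w.$$
Therefore $\sum_w\bigl|\log\|x\|_w\bigr|\ll N^2$.

The family $(-\log\|e\|_w)_w$ is a Weil function for $\Theta$, and hence a difference of Weil functions for $\Theta^+$ and $\Theta^-$. A Weil function for an effective divisor is bounded below at each place, and is non-negative at almost all places. So the sum of its absolute values is at most the corresponding height plus a constant. It follows that
$$\sum_w\bigl|\log\|e(bP_j,R)\|_w\bigr|\ll\hat h(bP_j)+\hat h(R)+1\ll N^2.$$

We have shown that $h(\vartheta_{j,b}(\eta(n)))\ll N^2$. Also $h(z(R))\ll N^2$. By \eqref{mon}, the height in the statement is at most
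$$L\,h(z(R))+\sum_{j=1}^r\Bigl(L\,h(\vartheta_{j,N}(\eta(n)))+\sum_{b<N}h(\vartheta_{j,b}(\eta(n)))\Bigr)\ll LN^2+N^3.$$
Since $N\leq L$, this proves the lemma.
\end{proof}

The group $G$ has dimension $r+1$. The next lemma shows that $r$ analytic parameters suffice on the image of $\eta$. This is the only place where \eqref{hyper} is used.

\begin{lemma}\label{anal}
There are series $\varphi_1,\ldots,\varphi_\Delta\in\ZZ_p[[X_1,\ldots,X_r]]$ and a map $\xi:\ZZ^m\to(p\ZZ_p)^r$ such that $f_k(\eta(n))=\varphi_k(\xi(n))$ for all $k$ and $n$.
\end{lemma}

\begin{proof}
Choose a $\ZZ_p$-basis $\omega_1,\ldots,\omega_{r-1}$ of the saturated submodule
$$\Bigl\{(a_j)\in\ZZ_p^r\Bigm|\sum_jv_ja_j=0\Bigr\}.$$
The vector $(\log_ps(\eta(n)_j))_j$ belongs to this submodule and is divisible by $p^2$. So it equals $p\sum_{l<r}\xi_l(n)\omega_l$ with $\xi_l(n)\in p\ZZ_p$. Put $\xi_r(n):=z(\pi(\eta(n)))\in p\ZZ_p$.

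We have $s([b]x)=s(x)^b$. By \eqref{theta}, for $b\geq1$ the number $\vartheta_{j,b}(\eta(n))$ is therefore the value at $\xi(n)$ of the series
$$\exp\Bigl(pb\sum_{l<r}\omega_{l,j}X_l\Bigr)\cdot u(z(bP_j),X_r).$$
This series has coefficients in $\ZZ_p$, since $\exp(pX)\in\ZZ_p[[X]]$. The claim now follows from \eqref{mon}.
\end{proof}

\subsubsection{Completion of the proof}\label{step4}

Suppose that $m>r(r+2)$. Let $C$ be any positive integer and take $L:=CN^r$, so that
$$\Delta=C^{r+1}N^{r(r+2)}.$$
For $N$ large in terms of $C$, we have $(N+1)^m>(r+1)!\,c_1\Delta$. By Proposition \ref{zero}, no non-trivial linear combination of the $f_k$ then vanishes on $\eta(\Sigma)$. Hence there are $n_1,\ldots,n_\Delta\in\Sigma$ such that
$$\delta:=\det\bigl(f_k(\eta(n_l))\bigr)_{k,l}\in F$$
is non-zero.

Expanding the determinant and using Lemma \ref{arith}, we get
$$\ord_p(\delta)\log p\leq[F:\QQ]\,h(\delta)\ll\Delta\log\Delta+\Delta LN^2\ll\Delta LN^2.$$
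On the other hand, Lemmas \ref{anal} and \ref{det} give
$$\ord_p(\delta)\geq\frac\Delta2\Bigl(\Bigl(\frac\Delta2\Bigr)^{1/r}-1\Bigr).$$
Together these imply $\Delta^{1/r}\ll LN^2$. But $\Delta^{1/r}=NL^{1+1/r}=C^{1/r}LN^2$. So $C$ is bounded by a constant independent of $L$ and $N$. Since $C$ was arbitrary, this is a contradiction.\qed

\section{Shadow lines}\label{sec sh}

In this section we prove Theorem \ref{thmB}. The set $\cK$ was defined in \S\ref{i2}.

\begin{hypothesis}\label{hyp}\
\begin{itemize}
\item[(i)] The rank $r$ of $E(\QQ)$ is even and positive.
\item[(ii)] The group $\Sha(E/\QQ)[p^\infty]$ is finite.
\end{itemize}
\end{hypothesis}

\begin{remark}\label{rem K}
Assume Hypothesis \ref{hyp}. The root number of $E$ is then $+1$, by the $p$-parity theorem \cite{DD}. By \cite{BFH}, any finite set of primes splits in some imaginary quadratic field $K$ with $\ord_{s=1}L(E^K,s)=1$. Enlarging the finite set repeatedly, we see that $\cK$ contains infinitely many fields of odd discriminant.

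For $K\in\cK$, the theorems of Gross--Zagier \cite{GZ} and Kolyvagin \cite{Kol} show that $E(K)^-$ has rank one and that $\Sha(E^K/\QQ)$ is finite. In particular, $\Sha(E/K)[p^\infty]$ is finite. We choose a point $R_K\in E(K)^-$ of infinite order.
\end{remark}

\subsection{Existence of universal norms}

Fix $K\in\cK$ and put
$$\cU:=\varprojlim_nE(K_n)\otimes\ZZ_p,$$
the limit being taken along the trace maps. The regularized Heegner points of $p$-power conductor form an element of $\cU$ (see \cite[\S2.5]{BD}). By the theorem of Cornut and Vatsal \cite{Cor}, \cite{CV}, this element is not $\Lambda$-torsion, and the rank of $E(K_n)$ is unbounded.

The following is a variant of \cite[Corollary 4.4]{MR} which needs finiteness only at the bottom of the tower.

\begin{proposition}\label{exist}
Assume Hypothesis \ref{hyp}. Then there is $u=(u_n)\in\cU$ such that $u_0$ has infinite order. In particular, $L_K\neq0$.
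\end{proposition}

\begin{proof}
We first observe that the $p$-primary group
$$J:=\ker\bigl(H^1(K,E)\to H^1(K_\infty,E)\bigr)$$
is finite. Indeed, the corresponding local kernels are finite and almost all zero, because the reduction at $p$ is good and ordinary (see \cite[Lemmas 3.3 and 3.4]{Gr}). The locally trivial elements of $J$ lie in the finite group $\Sha(E/K)[p^\infty]$.

Let $S$ consist of $p$, $\infty$ and the bad primes, and put $H:=\varprojlim_nH^1(G_{K_n,S},T)$. This is a finitely generated $\Lambda$-module, and $H/(\gamma-1)H$ injects into $H^1(G_{K,S},T)$. Let $B_n$ be the $p$-adic Tate module of $H^1(K_n,E)$. The Kummer sequences
$$0\to E(K_n)\otimes\ZZ_p\to H^1(G_{K_n,S},T)\to B_n$$
identify $\cU$ with a submodule of $H$.

We claim that $\cU/(\gamma-1)\cU\to E(K)\otimes\ZZ_p$ is injective. Let $u\in\cU$ satisfy $u_0=0$, and write $u=(\gamma-1)x$ with $x\in H$. The image $b_n\in B_n$ of $x_n$ is fixed by $\Gamma$ and has corestriction $b_0$. Hence
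$${\rm res}_{K_n/K}(b_0)=p^nb_n.$$
It follows that, for every $n$, the component of $b_0$ in $H^1(K,E)[p^n]$ lies in $J$. As $J$ is finite, $b_0$ is torsion. Tate modules are torsion-free, so $b_0=0$, and then $b_n=0$ for all $n$. Thus $x\in\cU$, which proves the claim.

The $\Lambda$-module $\cU$ is finitely generated and has positive rank. So $\cU/(\gamma-1)\cU$ has positive $\ZZ_p$-rank, and the proposition follows.
\end{proof}

\subsection{Variation with the field}

\begin{theorem}\label{shadow}
Assume Hypothesis \ref{hyp}.
\begin{itemize}
\item[(i)] For all but at most three $K\in\cK$, we have $0\neq L_K\subset E(\QQ)\otimes\QQ_p$. If $r=2$, then for these fields $L_K$ is the line
$$\{v\in E(\QQ)\otimes\QQ_p\mid\langle v,R_K\rangle_K=0\}.$$
\item[(ii)] A non-zero vector $v\in E(\QQ)\otimes\QQ_p$ lies in $L_K$ for at most $r(v)(r(v)+2)$ fields $K\in\cK$.
\item[(iii)] The fibres of the map $K\mapsto L_K$ on $\cK$ have at most $r(r+2)$ elements. In particular, infinitely many distinct subspaces of $E(\QQ)\otimes\QQ_p$ are of the form $L_K$.
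\end{itemize}
\end{theorem}

\begin{proof}
(i) Fix $P\in E(\QQ)$ of infinite order. Theorem \ref{main}, applied to the single point $P$, shows that $\langle P,R_K\rangle_K\neq0$ for all but at most three $K\in\cK$. Take such a field. Write an element of $L_K$ as $v+aR_K$, with $v\in E(\QQ)\otimes\QQ_p$ and $a\in\QQ_p$. By Lemma \ref{kernel}, pairing it with $P$ gives $a=0$, and pairing it with $R_K$ gives $\langle v,R_K\rangle_K=0$. So $L_K$ lies in a hyperplane of $E(\QQ)\otimes\QQ_p$. It is non-zero by Proposition \ref{exist}, and hence equals this hyperplane when $r=2$.

(ii) If $v\in L_K$, then $\langle v,R_K\rangle_K=0$ by Lemma \ref{kernel}. So $K$ contributes one to the sum in Theorem \ref{main}.

(iii) If $L_K=L_{K'}$ in $E(\overline\QQ)\otimes\QQ_p$ with $K\neq K'$, then this space lies in $E(\QQ)\otimes\QQ_p$. It is non-zero, so (ii) bounds the fibre. The last assertion follows from (i), since $\cK$ is infinite.
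\end{proof}

\section{Anticyclotomic Iwasawa theory}\label{sec app}

In this section we assume Hypothesis \ref{hyp} with $r=2$, and we prove Theorem \ref{thmC}.

\subsection{Selmer complexes at the trivial character}

Fix $K\in\cK$ and put $M:=E(K)\otimes\QQ_p$. Let $\cO$ be the localization of $\Lambda$ at the augmentation ideal. It is a discrete valuation ring with uniformizer $t:=\gamma-1$ and residue field $\QQ_p$. We use Nekov\'a\v{r}'s Selmer complexes \cite{Nek} for $T\otimes\Lambda$, always tensored with $\cO$.

For $w\nmid p$ the complex $\rgamma(K_w,V)$ is acyclic, so the local complex at $w$ is acyclic over $\cO$. For $w\mid p$, let $0\to T^+\to T\to T^-\to0$ be the ordinary filtration, and put
$$U_w^\pm:=\rgamma(K_w,T^\pm\otimes\Lambda)\otimes_\Lambda\cO.$$
The cohomology of $V^\pm:=T^\pm\otimes\QQ_p$ over $K_w=\QQ_p$ is one-dimensional and concentrated in degree one. Hence $U_w^\pm\simeq\cO[-1]$.

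For $a,b\in\{{\rm str},{\rm ord},{\rm rel}\}$, let $C_{a,b}$ be the Selmer complex over $\cO$ with the strict, ordinary or relaxed condition $a$ at $\fp$ and $b$ at $\bar\fp$. Put $C:=C_{{\rm ord},{\rm ord}}$. We use the following standard facts.
\begin{itemize}
\item[(a)] The complex $C\otimes^{\mathbf L}_\cO\QQ_p$ is the Selmer complex of $V$. Since $\Sha(E/K)[p^\infty]$ is finite, its cohomology is $M$ in degree one, the dual $M^*$ in degree two, and zero otherwise (see \cite[\S\S8.10, 9.6 and 9.7]{Nek}).
\item[(b)] The Bockstein map $\beta:M\to M^*$ of $C$ is given by $\langle\cdot,\cdot\rangle_K$, up to a non-zero scalar (see \cite[\S\S11.1--11.3]{Nek}, together with \cite{Nek93} and \cite[\S1.11]{MT}).
\item[(c)] Let $X_{\rm ord}$ be the Pontryagin dual of ${\rm Sel}_{p^\infty}(E/K_\infty)$. Let $X_{\rm Gr}$ be the dual of the Selmer group over $K_\infty$ which is strict at $\fp$ and relaxed at $\bar\fp$. Up to the involution $\gamma\mapsto\gamma^{-1}$, global duality gives
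$$H^2(C)\simeq X_{\rm ord}\otimes_\Lambda\cO,\qquad H^2(C_{{\rm rel},{\rm str}})\simeq X_{\rm Gr}\otimes_\Lambda\cO$$
(see \cite[\S\S8.9 and 9.6]{Nek}).
\end{itemize}
In \cite{BCS}, the module $X_{\rm Gr}$ is defined with the unramified condition in place of the strict one. This makes no difference over $\cO$, because $V$ has no invariants or coinvariants under $G_{\QQ_p}$.

\begin{lemma}\label{ordinary}
Suppose that $\langle\cdot,\cdot\rangle_K$ is not identically zero. Then
$$H^2(C)\simeq\cO\oplus(\cO/t)^2.$$
Moreover, $H^1(C)$ is free of rank one, and its image in $M$ is $L_K=\ker\beta$.
\end{lemma}

\begin{proof}
By Lemma \ref{kernel}, the pairing has rank two and its kernel is a line in $E(\QQ)\otimes\QQ_p$. This line is $L_K$, by Proposition \ref{exist}.

By (a), we can represent $C$ by $\cO^3\xrightarrow{tA}\cO^3$ in degrees one and two, and $A$ reduces to $\beta$ modulo $t$. By (b), the Smith normal form of $A$ is ${\rm diag}(1,1,a)$ with $a\in t\cO$. Since the rank of $E(K_n)$ is unbounded, $X_{\rm ord}$ is not $\Lambda$-torsion. So $a=0$ by (c). All the claims follow.
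\end{proof}

Let $v_0$ span the kernel of the formal logarithm $E(\QQ)\otimes\QQ_p\to\QQ_p$. This vector is independent of $K$.

\begin{proposition}\label{greenberg}
If $\langle v_0,R_K\rangle_K\neq0$, then $X_{\rm Gr}\otimes_\Lambda\cO\simeq(\cO/t)^2$.
\end{proposition}

\begin{proof}
Lemma \ref{ordinary} applies, and $L_K$ is a line in $E(\QQ)\otimes\QQ_p$ different from $\QQ_pv_0$. Hence the localization map
\begin{equation}\label{loc}
L_K\to H^1(K_w,V^+)=E(K_w)\,\widehat\otimes\,\QQ_p
\end{equation}
is an isomorphism for both $w=\fp$ and $w=\bar\fp$. By Nakayama's lemma, $H^1(C)\to H^1(U_{\bar\fp}^+)$ is an isomorphism. The exact triangle
$$C_{{\rm ord},{\rm str}}\to C\to U_{\bar\fp}^+$$
then gives $H^2(C_{{\rm ord},{\rm str}})\simeq H^2(C)$. From the exact triangle
$$C_{{\rm ord},{\rm str}}\to C_{{\rm rel},{\rm str}}\to U_\fp^-$$
we deduce that $H^2(C_{{\rm rel},{\rm str}})$ is the cokernel of the connecting map
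$$\partial:H^1(U_\fp^-)\to H^2(C).$$

Compose $\partial$ with the projection onto $H^2(C)/{\rm tors}\simeq\cO$. Modulo $t$, the composite is the map
$$H^1(K_\fp,V^-)\to\coker\beta=L_K^*.$$
By Poitou--Tate duality this is, up to sign, the dual of \eqref{loc}. So the composite is an isomorphism, and $\coker\partial\simeq H^2(C)_{\rm tors}\simeq(\cO/t)^2$. We conclude by (c).
\end{proof}

\subsection{The Bertolini--Darmon--Prasanna $p$-adic $L$-function}

\begin{theorem}\label{bdp}
Suppose that $p>3$ and that $E[p]$ is an irreducible representation of $G_\QQ$. Then, for all but at most eight $K\in\cK$ of odd discriminant,
$$\ord_{t=0}\cL_p^{\rm BDP}(E/K)=2.$$
\end{theorem}

\begin{proof}
Under these assumptions, Burungale, Castella and Skinner prove that $X_{\rm Gr}$ is $\Lambda$-torsion and that $\cL_p^{\rm BDP}(E/K)$ generates its characteristic ideal in $(\Lambda\,\widehat\otimes\,\ZZ_p^{\rm ur})\otimes\QQ_p$ \cite[Theorem 1.2.4(a)]{BCS}. So the order of vanishing is the length of $X_{\rm Gr}\otimes_\Lambda\cO$. By Theorem \ref{main}, we have $\langle v_0,R_K\rangle_K\neq0$ for all but at most eight $K\in\cK$. For these fields the length is two, by Proposition \ref{greenberg}.
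\end{proof}

\subsection{Cyclotomic heights in the anticyclotomic tower}

Fix a non-zero continuous homomorphism $\lambda^{\rm cyc}:\mathbb A_\QQ^\times/\QQ^\times\to\ZZ_p$. Let $(\cdot,\cdot)_n$ be the Mazur--Tate pairing on $E(K_n)$ attached to $\lambda^{\rm cyc}\circ{\rm N}_{K_n/\QQ}$. For a character $\chi$ of $\Gal(K_n/K)$, let $M_\chi$ be the $\chi$-eigenspace of $E(K_n)\otimes\overline\QQ_p$.

\begin{theorem}\label{cyc}
Suppose that $\langle\cdot,\cdot\rangle_{\lambda^{\rm cyc}}$ is not identically zero on $E(\QQ)$. Then all but at most sixteen $K\in\cK$ have the following property. For all but finitely many finite order characters $\chi$ of $\Gamma$, the spaces $M_\chi$ and $M_{\chi^{-1}}$ are one-dimensional, and the cyclotomic pairing between them is non-zero.
\end{theorem}

\begin{proof}
A non-zero symmetric form on a plane has at most two isotropic lines. If the cyclotomic pairing on $E(\QQ)\otimes\QQ_p$ has such lines, we discard the fields for which $\langle\cdot,R_K\rangle_K$ vanishes on one of them. If it has none, we discard the fields for which $\langle\cdot,\cdot\rangle_K$ is zero. By Theorem \ref{main}, at most sixteen fields are discarded. For any remaining $K$, Lemma \ref{ordinary} applies and the line $L_K$ is not isotropic.

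Take $u\in\cU$ as in Proposition \ref{exist}, and put
$$\mathcal H_n:=\sum_{\sigma\in\Gal(K_n/K)}(u_n,\sigma u_n)_n\,\sigma^{-1}.$$
By \eqref{proj} and \eqref{den}, these elements define an element $\mathcal H\in p^{-c}\Lambda$. Its augmentation is $(u_0,u_0)_0$, which is non-zero because $u_0$ spans $L_K$. By the Weierstrass preparation theorem, $\chi(\mathcal H)\neq0$ for all but finitely many $\chi$. For these characters the pairing between $M_\chi$ and $M_{\chi^{-1}}$ is non-zero.

Finally, $X_{\rm ord}$ has $\Lambda$-rank one by Lemma \ref{ordinary}. Mazur's control theorem \cite[Theorem 1.2]{Gr} then gives $\dim M_\chi\leq1$ for all but finitely many $\chi$.
\end{proof}

\appendix

\section{A zero estimate}\label{app zero}

This appendix proves the zero estimate used in \S\ref{step4}. The argument is that of Masser and W\"ustholz \cite{MW}, carried out with two separate degrees.

We work over $\overline\QQ$. Let $P_1,\ldots,P_r$ be points of $E$ which are linearly independent over $\ZZ$, and let $\pi:G\to E$ be the corresponding extension by $\GG_m^r$. Let $A$ and $B$ be positive integers. A rational function on $G$ has \emph{type $(A,B)$} if it is a sum of functions which are homogeneous under $\GG_m^r$ with weights in $\{0,\ldots,A\}^r$, and whose poles on $G$ are all bounded by $\pi^*\mathfrak b$ for one effective divisor $\mathfrak b$ of degree $B$.

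\begin{proposition}\label{zero}
Let $\eta:\ZZ^m\to G(\overline\QQ)$ be a homomorphism such that $\pi\circ\eta$ is injective. Suppose that a non-zero function $f$ of type $(A,B)$ is regular and zero at $\eta(n)$ for all $n\in\{0,\ldots,(r+1)N\}^m$. Then
$$(N+1)^m\leq(r+1)!\,A^rB.$$
\end{proposition}

\begin{lemma}\label{bezout}
Let $X$ be a projective variety of dimension $d$ and $D$ an ample divisor on $X$. Any intersection of effective Cartier divisors numerically equivalent to $D$ has at most $D^d$ irreducible components.
\end{lemma}

\begin{proof}
For a closed subset $Y$, let $\deg Y$ be the sum of the positive integers $D^{\dim W}\cdot W$ over its irreducible components $W$. Let $Z$ be one of the divisors. If $W\not\subset Z$, then the components of $W\cap Z$ have total degree at most that of $W$. So $\deg(Y\cap Z)\leq\deg Y$. The intersection in the statement is reached from $X$ in finitely many such steps, and $\deg X=D^d$.
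\end{proof}

\begin{lemma}\label{dense}
If $g\in G(\overline\QQ)$ and $\pi(g)$ has infinite order, then $\ZZ g$ is Zariski dense in $G$.
\end{lemma}

\begin{proof}
The Zariski closure $G'$ surjects onto $E$, so $G/G'$ is a quotient of $\GG_m^r$. If $G'\neq G$, then $G$ has a character whose restriction to $\GG_m^r$ is a non-zero weight $(k_j)$. The push-out of $G$ along this weight splits. Hence $\sum_jk_jP_j=0$, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{zero}]
Let $\overline G\to E$ be the $(\mathbb P^1)^r$-bundle associated with $G$. Let $H_j$ be the divisor on which the $j$-th coordinate is $\infty$, and let $\Phi$ be the class of a fibre. Translations of $G$ extend to $\overline G$, and they preserve each $H_j$ and the numerical class of $\Phi$.

The normal bundle of $H_j$ is pulled back from a line bundle of degree zero on $E$. So $H_j$ is nef and $H_j^2$ is numerically zero. Also $\Phi^2=0$ and $H_1\cdots H_r\Phi=1$. The divisor $\sum_jH_j$ is nef and relatively ample, so
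$$D:=A\sum_jH_j+B\Phi$$
is ample. We have $D^{r+1}=(r+1)!\,A^rB$. The divisor $Z:={\rm div}(f)+A\sum_jH_j+\pi^*\mathfrak b$ is effective and numerically equivalent to $D$.

For $0\leq i\leq r+1$, put
$$Y_i:=\{g\in G\mid g+\eta(n)\in Z\text{ for all }n\in\{0,\ldots,iN\}^m\}.$$
These $r+2$ closed subsets of $G$ form a decreasing chain. They all contain $0$ and have dimension at most $r$. So $\dim Y_i=\dim Y_{i+1}$ for some $i$. Let $W$ be a component of $Y_{i+1}$ of this dimension.

For $n\in\{0,\ldots,N\}^m$, the translate $W+\eta(n)$ is contained in $Y_i$, and is therefore a component of $Y_i$. These translates are pairwise distinct. Otherwise $W$ would be stable under $\eta(n)$ for some non-zero $n\in\ZZ^m$, and so under all of $G$ by Lemma \ref{dense}. Thus $Y_i$ has at least $(N+1)^m$ components. By Lemma \ref{bezout}, it has at most $D^{r+1}$.
\end{proof}

\section{$p$-adic interpolation determinants}

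We record the $p$-adic form of the basic estimate in Laurent's method \cite{Lau}.

\begin{lemma}\label{det}
Let $\varphi_1,\ldots,\varphi_\Delta\in\ZZ_p[[X_1,\ldots,X_r]]$ and $\xi_1,\ldots,\xi_\Delta\in(p\ZZ_p)^r$. Then
$$\ord_p\det\bigl(\varphi_k(\xi_l)\bigr)_{k,l}\geq\frac\Delta2\Bigl(\Bigl(\frac\Delta2\Bigr)^{1/r}-1\Bigr).$$
\end{lemma}

\begin{proof}
By multilinearity and continuity, we may assume that each $\varphi_k$ is a monomial. We may also assume that these monomials are distinct, since otherwise the determinant is zero. Put $d:=\lfloor(\Delta/2)^{1/r}\rfloor$. At most $d^r\leq\Delta/2$ monomials have degree less than $d$. So at least $\Delta/2$ rows of the matrix are divisible by $p^d$.
\end{proof}

\end{document}
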